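\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\wto}{\rightharpoonup}
\newcommand{\dr}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

\title[Global weak solutions to Yang--Mills evolution problems]{Existence of global weak solutions to parabolic and hyperbolic Yang--Mills equations in arbitrary dimension}
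\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 58E15, 35D30; Secondary 35K55, 35L70, 35A15}

\begin{document}

\begin{abstract}
Global weak solutions are shown to exist for the Yang--Mills heat flow and for the hyperbolic Yang--Mills equations, in every dimension, for every compact structure group and for arbitrary data of finite energy. They satisfy the energy inequality and, on closed manifolds, agree with the smooth solution as long as there is one. The solutions are obtained by variational time stepping on the set of finite-energy connections, on which the Yang--Mills operator is shown to be weakly closed.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Geometric evolution equations usually come with one coercive quantity, their energy, and in high dimensions this quantity is too weak to prevent singularities. It is then a basic question whether the evolution can be continued in a weaker sense. For the harmonic map heat flow this was answered in all dimensions by Chen and Struwe~\cite{CS}, and for wave maps into spheres by Shatah~\cite{Shatah}. The present work treats the corresponding question for the Yang--Mills equations.

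As a model problem, let $\fg$ be the Lie algebra of a compact matrix group and consider connections on $\R^n$, that is, $\fg$-valued one-forms $A=\sum_\mu A_\mu\,\dr x^\mu$. The curvature and the energy of $A$ are
\[
(F_A)_{\mu\nu}=\partial_\mu A_\nu-\partial_\nu A_\mu+[A_\mu,A_\nu],\qquad E(A)=\frac12\int|F_A|^2\,\dr x .
\]
With the covariant exterior derivative $d_A$ and its formal adjoint $d_A^*$, the Yang--Mills heat flow is
\begin{equation}\label{eq:heat}
\partial_tA+d_A^*F_A=0,
\end{equation}
and the Yang--Mills equations on Minkowski space $\R^{1+n}$ in the temporal gauge are
\begin{equation}\label{eq:wave}
\partial_t^2A+d_A^*F_A=0,\qquad d_A^*\partial_tA=0 .
\end{equation}
The second equation in~\eqref{eq:wave} is the Gauss law. Both problems are energy critical for $n=4$ and supercritical for $n\ge5$.

In either case, the energy controls $F_A$ and $\partial_tA$ in $L_2$, and hence $A$ only in $L_{2,\loc}$. The nonlinear terms $[A,A]$ and $[A,F_A]$ of approximate solutions are thus products of weakly convergent sequences, with no bound better than $L_1$. The usual remedy is a Coulomb gauge. This requires the curvature to be small in $L_{n/2}$~\cite{Uhlenbeck} or in a scale invariant Morrey norm~\cite{TT}, which for $n\ge5$ does not follow from an energy bound.

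We prove that~\eqref{eq:heat} and~\eqref{eq:wave} nevertheless have weak solutions for all times, whenever the initial connection is locally square integrable and the initial energy is finite (Theorems~\ref{thm:heat} and~\ref{thm:wave}). This holds in every dimension, and $\R^n$ may be replaced by any principal bundle with compact structure group over any Riemannian manifold. No smallness or symmetry is assumed. The equations, including the Gauss law, hold in the sense of distributions without defect measures, and the energy inequality is satisfied. On closed manifolds, these properties force the solution to coincide with the smooth one up to the first singular time (Theorem~\ref{thm:unique}). We make no claim about regularity or uniqueness after that time.

The time stepping by minimization is taken from the existence proof of Bachmayr, Eisenmann, Kieri and Uschmajew~\cite{BEKU} for dynamical low-rank approximations. There, each time step is a minimization on a weakly closed nonconvex set, carried out without fixing a parametrization. The elements of this set have a factorization with additional regularity, which controls the part of the operator that is not compatible with the geometry. In the limit, a given test function is replaced by one adapted to the discrete solution. We minimize on the set of connections of finite energy, where the other two steps have analogues. The counterpart of the singular value decomposition is a splitting of the connection, on small cubes, into a pure gauge and a remainder that is controlled by the curvature. The adapted test functions are obtained by conjugation with the gauge factors. Since they depend on the discrete solution, we need discrete equations that hold for all test functions. Minimization provides such equations, whereas a Galerkin method does not.

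For the flow~\eqref{eq:heat}, global smooth solutions are known for $n\le3$~\cite{Rade} and for holomorphic bundles over compact K\"ahler manifolds~\cite{Donaldson}. For $n=4$, global weak solutions were constructed in~\cite{Struwe94,Schlatter}, and Waldron~\cite{Waldron} excluded singularities in finite time. For $n\ge5$ such singularities do occur~\cite{Naito,Gastel}, and their structure has been studied in~\cite{HT,KS}. The hyperbolic problem is globally well posed for $n=3$~\cite{EM,KM}, and for $n=4$ below the energy threshold identified by Oh and Tataru~\cite{OT}. Blow-up occurs for $n=4$~\cite{KST} and in supercritical dimensions~\cite{CST}. To our knowledge, global existence for general data has not been known, in any weak sense, for~\eqref{eq:heat} with $n\ge5$ or for~\eqref{eq:wave} with $n\ge4$.

Two static results are closest to our compactness statement, Proposition~\ref{prop:weak}. Petrache and Rivi\`ere~\cite{PR} introduced a class of weak connections with $L_2$ curvature, defined by a condition on slices, proved that it is weakly closed modulo gauge, and solved the Yang--Mills Plateau problem in dimension five. Chen and Giron~\cite{CG} derived weak continuity of the curvature and of the Yang--Mills equations from the div--curl lemma, for connections bounded in $L_p$ with $p>2$. The evolution problems require the endpoint $p=2$ in a prescribed gauge, and we obtain it without any condition on slices. From the theory of variational time stepping we also borrow De~Giorgi's interpolation~\cite{AGS,RS} and the treatment of inertia by a time delay due to Bene\v{s}ov\'a, Kampschulte and Schwarzacher~\cite{BKS}.

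Section~\ref{sec:formulation} establishes the weak continuity properties of connections and formulates the two problems. The time-stepping scheme is set up in section~\ref{sec:discretization}. Section~\ref{sec:existence} contains the uniqueness and existence theorems, together with the convergence proof for the scheme, and section~\ref{sec:hyperbolic} completes the hyperbolic case. Some remaining questions are collected in section~\ref{sec:outlook}. The splitting of connections is proved in appendix~\ref{app}.

\section{Weak formulation}\label{sec:formulation}

Throughout, $G$ is a closed subgroup of an orthogonal group, which covers all compact Lie groups. Its Lie algebra $\fg$ carries an inner product $\langle\cdot,\cdot\rangle$ that is invariant under conjugation with elements of $G$. We begin with the local properties of connections on which the later sections rely.

\subsection{Some features of connections with finite energy}

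Let $U\subset\R^N$ be open and bounded. Later $N$ will be either the dimension of space or that of space-time. For $A\in L_2(U;\fg^N)$, the curvature $F_A$ is defined as a distribution, since $[A_\mu,A_\nu]$ is integrable. We write $D^A_\mu\varphi=\partial_\mu\varphi+[A_\mu,\varphi]$.

\subsubsection{Pure gauges}
Let $Q$ be an open cube and let $H^1(Q;G)$ be the set of matrix-valued $H^1$ functions with values in $G$ almost everywhere. For $g\in H^1(Q;G)$ we define $\omega=\omega(g)$ by $\omega_\mu=-(\partial_\mu g)g^{-1}$. Then
\begin{equation}\label{eq:pure}
F_\omega=0,\qquad D^\omega_\mu(g\psi g^{-1})=g(\partial_\mu\psi)g^{-1}\quad\text{for all }\psi\in H^1(Q;\fg)\cap L_\infty(Q;\fg).
\end{equation}
Indeed, since $g^{-1}=g^T$ and $\omega_\mu$ is skew-symmetric, both $\partial_\mu\omega_\nu-\partial_\nu\omega_\mu$ and $-[\omega_\mu,\omega_\nu]$ equal $\partial_\mu g\,\partial_\nu g^T-\partial_\nu g\,\partial_\mu g^T$. The second identity is the product rule.

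On small cubes, every connection of finite energy is close to a pure gauge.

\begin{lemma}\label{lem:split}
Let $A$ and $F_A$ be square integrable on $U$, and let $Q$ be an open cube of side length $\delta$ with $\overline Q\subset U$. Then there are $g\in H^1(Q;G)$ and $b\in L_2(Q;\fg^N)$ such that
\[
A=\omega(g)+b\quad\text{on }Q,\qquad \|b\|_{L_2(Q)}\le C\delta\,\|F_A\|_{L_2(Q)},
\]
where $C$ depends only on $N$.
\end{lemma}

The proof is given in appendix~\ref{app}. Note that no smallness of the curvature is required.

\subsubsection{Weak continuity}
The pure gauge part can be handled exactly by~\eqref{eq:pure}, and the remainder contributes an error of order $\delta$ to the nonlinear terms. As $\delta$ is arbitrary, these terms pass to weak limits.

\begin{proposition}\label{prop:weak}
Let $A_k\wto A$ in $L_2(U;\fg^N)$, and let $F_{A_k}$ be bounded in $L_2(U)$.
\begin{itemize}
\item[\upshape(a)] The curvature $F_A$ belongs to $L_2(U)$, and $F_{A_k}\wto F_A$ in $L_2(U)$.
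\item[\upshape(b)] Let $\sigma_k\wto\sigma$ in $L_2(U;\fg^N)$ and $f_k\wto f$ in $L_1(U;\fg)$. If
\begin{equation}\label{eq:div}
\int_U\sum_{\mu}\langle\sigma_k^\mu,D_\mu^{A_k}\varphi\rangle\,\dr x=\int_U\langle f_k,\varphi\rangle\,\dr x\quad\text{for all }\varphi\in C_c^\infty(U;\fg)
\end{equation}
holds for every $k$, then it also holds with $(A,\sigma,f)$ in place of $(A_k,\sigma_k,f_k)$.
\end{itemize}
\end{proposition}

\begin{proof}
For (a) we set $\sigma_k=0$. It suffices to assume $F_{A_k}\wto F$ and to show that $F=F_A$.

Fix $\varphi\in C_c^\infty(U;\fg)$ with $|\varphi|\le1$. For small $\delta\in(0,1)$, cover $\supp\varphi$ by finitely many open cubes $Q$ of side length $\delta$ with $\overline Q\subset U$, such that no point lies in more than $2^N$ of them. Write $\varphi=\sum_Q\varphi_Q$ with $\varphi_Q\in C_c^\infty(Q;\fg)$ and $|\varphi_Q|\le1$.

On each cube, Lemma~\ref{lem:split} gives $A_k=\omega(g_k)+b_k$. Since $\omega(g_k)$ is bounded in $L_2(Q)$, the $g_k$ are bounded in $H^1(Q)$. After passing to a subsequence, we may assume on every cube that $g_k\to g\in H^1(Q;G)$ weakly in $H^1$ and almost everywhere, and that
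\[
e_Q=\lim_{k\to\infty}\int_Q\bigl(|A_k|^2+|F_{A_k}|^2+|\sigma_k|^2\bigr)\,\dr x
\]
exists. Then $\omega(g_k)\wto\omega(g)$ and $b_k\wto b=A-\omega(g)$ in $L_2(Q)$. With $C$ independent of $\delta$ and $Q$, we have
\begin{equation}\label{eq:bk}
\|b\|_{L_2(Q)}\le\limsup_{k\to\infty}\|b_k\|_{L_2(Q)}\le C\delta\,e_Q^{1/2},\qquad\sum_Qe_Q\le C .
\end{equation}

(a) Subtracting $F_{\omega(g_k)}=0$ from $F_{A_k}$, we obtain on $Q$
\[
(F_{A_k})_{\mu\nu}=\partial_\mu b_{k,\nu}-\partial_\nu b_{k,\mu}+R_k,\qquad|R_k|\le C|b_k|\bigl(|A_k|+|b_k|\bigr).
\]
The same formula holds for $A$ and $b$. The linear terms converge as distributions, and by~\eqref{eq:bk} the remainders have $L_1(Q)$-norm at most $C\delta e_Q$ in the limit. Hence the distribution $(F-F_A)_{\mu\nu}$, applied to $\varphi_Q$, has modulus at most $C\delta e_Q$. Summing over $Q$ and letting $\delta\to0$ shows that it vanishes on $\varphi$.

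(b) By mollification and dominated convergence, \eqref{eq:div} extends to all compactly supported $\varphi\in H^1\cap L_\infty$. We use the test functions
\[
\varphi_k=g_k\psi g_k^{-1},\qquad\text{where }\psi=g^{-1}\varphi_Q\,g .
\]
They satisfy $|\varphi_k|\le1$ and $\varphi_k\to\varphi_Q$ almost everywhere. The $f_k$ are uniformly integrable, so Egorov's theorem gives $\int\langle f_k,\varphi_k\rangle\to\int\langle f,\varphi_Q\rangle$. By~\eqref{eq:pure},
\[
D_\mu^{A_k}\varphi_k=g_k(\partial_\mu\psi)g_k^{-1}+[b_{k,\mu},\varphi_k],\qquad
D_\mu^{A}\varphi_Q=g(\partial_\mu\psi)g^{-1}+[b_\mu,\varphi_Q].
\]
By dominated convergence, $g_k(\partial_\mu\psi)g_k^{-1}\to g(\partial_\mu\psi)g^{-1}$ strongly in $L_2(Q)$, so this term can be paired with the weakly convergent $\sigma_k^\mu$. Estimating the two commutators by~\eqref{eq:bk}, we find
\[
\Bigl|\int_Q\sum_\mu\langle\sigma^\mu,D^A_\mu\varphi_Q\rangle-\langle f,\varphi_Q\rangle\,\dr x\Bigr|\le C\delta e_Q .
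\]
Summation over $Q$ and the limit $\delta\to0$ complete the proof.
\end{proof}

\subsection{Formulation of the problems}

Let $M$ be a Riemannian manifold without boundary of dimension $n\ge2$, not necessarily compact, and let $P$ be a smooth principal $G$-bundle over $M$ with adjoint bundle $\ad P$. We write $(\cdot,\cdot)$ and $\|\cdot\|$ for the $L_2$ inner product and norm of $\ad P$-valued forms on $M$. The Hilbert space of square integrable one-forms is denoted by $H$, and the space of smooth, compactly supported $p$-forms by $\Dc^p$.

A connection is of class $L_{2,\loc}$ if its coefficients in smooth local trivializations are locally square integrable. The difference of two such connections is an $\ad P$-valued one-form. The set of connections of finite energy is
\[
\Ac=\{A\text{ of class }L_{2,\loc}\colon F_A\in L_2(M)\},\qquad E(A)=\tfrac12\|F_A\|^2 .
\]
For $A\in\Ac$ and $\varphi\in\Dc^1$, the form $d_A\varphi$ is square integrable, and
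\begin{equation}\label{eq:expansion}
F_{A+\varphi}=F_A+d_A\varphi+\tfrac12[\varphi\wedge\varphi].
\end{equation}
Thus $A+\Dc^1\subset\Ac$. In general $\Ac$ is not convex, because of the quadratic term in the curvature.

We say that $A\in\Ac$ \emph{has the current} $J_A\in H$ if
\[
(F_A,d_A\varphi)=(J_A,\varphi)\quad\text{for all }\varphi\in\Dc^1 .
\]
This is the weak form of $d_A^*F_A=J_A$. Likewise, for $V\in H$ the equation $d_A^*V=0$ means that $(V,d_A\xi)=0$ for all $\xi\in\Dc^0$.

In a chart with volume density $\varrho$, with indices raised by the metric, we have
\begin{equation}\label{eq:chart}
\begin{aligned}
\bigl(F_A,d_A(\psi\,\dr x^\nu)\bigr)&=\int\sum_\mu\langle\varrho F_A^{\mu\nu},D^A_\mu\psi\rangle\,\dr x,\\
(V,d_A\xi)&=\int\sum_\mu\langle\varrho V^\mu,D_\mu^A\xi\rangle\,\dr x
\end{aligned}
\end{equation}
for $\fg$-valued test functions $\psi$ and $\xi$. Both expressions have the form of the left side of~\eqref{eq:div}. Proposition~\ref{prop:weak} and a partition of unity therefore give the following.

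\begin{corollary}\label{cor:weak}
Let $A_k\in\Ac$ have bounded energies, and let $A$ be a connection of class $L_{2,\loc}$ such that $A_k-A\wto0$ in $H$.
\begin{itemize}
\item[\upshape(a)] We have $A\in\Ac$ and $F_{A_k}\wto F_A$ in $L_2(M)$. In particular, $E(A)\le\liminf_kE(A_k)$.
\item[\upshape(b)] If the $A_k$ have currents that are bounded in $H$, then $A$ has a current and $J_{A_k}\wto J_A$ in $H$.
\item[\upshape(c)] Let $V_k\wto V$ in $H$. If $(V_k,d_{A_k}\xi)=\int_M\langle r_k,\xi\rangle$ for all $\xi\in\Dc^0$, where $r_k\to0$ in $L_1(M)$, then $d_A^*V=0$.
\end{itemize}
\end{corollary}

We can now state the weak forms of~\eqref{eq:heat} and~\eqref{eq:wave}. A prime denotes the time derivative.

\begin{problem}\label{prob:heat}
Given $A^0\in\Ac$, find $A\colon[0,\infty)\to\Ac$ with $A(0)=A^0$ and $A-A^0\in H^1(0,T;H)$ for every $T>0$, such that for almost all $t$,
\[
(A'(t),\varphi)+(F_{A(t)},d_{A(t)}\varphi)=0\quad\text{for all }\varphi\in\Dc^1,
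\]
and such that for all $t\ge0$,
\begin{equation}\label{eq:energyheat}
E(A(t))+\int_0^t\|A'\|^2\,\dr s\le E(A^0).
\end{equation}
\end{problem}

\begin{problem}\label{prob:wave}
Given $A^0\in\Ac$ and $V^0\in H$ with $d_{A^0}^*V^0=0$, find a weakly continuous $V\colon[0,\infty)\to H$ such that $A(t)=A^0+\int_0^tV\,\dr s$ belongs to $\Ac$ and satisfies, for all $t\ge0$,
\begin{gather}
(V(t),\varphi)+\int_0^t(F_A,d_A\varphi)\,\dr s=(V^0,\varphi)\quad\text{for all }\varphi\in\Dc^1,\label{eq:weakwave}\\
d_{A(t)}^*V(t)=0,\label{eq:gauss}\\
E(A(t))+\tfrac12\|V(t)\|^2\le E(A^0)+\tfrac12\|V^0\|^2 .\label{eq:energywave}
\end{gather}
\end{problem}

\begin{remark}\label{rem:cont}
Let $A-A^0$ be continuous in $H$ and let $E(A(t))$ be bounded. Then $F_{A(t)}$ is weakly continuous by Corollary~\ref{cor:weak}(a), and hence $t\mapsto(F_{A(t)},d_{A(t)}\varphi)$ is continuous for $\varphi\in\Dc^1$. Together with the energy inequalities, weak continuity also shows that $F_{A(t)}\to F_{A^0}$ and, in Problem~\ref{prob:wave}, $V(t)\to V^0$ strongly in $L_2$ as $t\to0$.
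\end{remark}

\section{Temporal discretization}\label{sec:discretization}

Both problems will be reduced to the forced flow
\begin{equation}\label{eq:forced}
\lambda A'+J_A=f\quad\text{on }(0,T),\qquad A(0)=A^0,
\end{equation}
where $\lambda>0$, $f\in L_2(0,T;H)$ and $A^0\in\Ac$. We discretize it on the set
\[
\Mc=\{B\in\Ac\colon B-A^0\in H\}.
\]
Let $h=T/K$ with an integer $K$, let $t_i=ih$, and let $f^{i+1}$ be the mean value of $f$ on $(t_i,t_{i+1})$. Given $A^i\in\Mc$ and $s>0$, consider the problem
\begin{equation}\label{eq:min}
m(s)=\min_{B\in\Mc}\Phi_s(B),\qquad\Phi_s(B)=E(B)+\frac{\lambda}{2s}\|B-A^i\|^2-(f^{i+1},B-A^i).
\end{equation}

\begin{lemma}\label{lem:min}
Problem~\eqref{eq:min} has a solution. Every solution $B$ has a current, and
\begin{equation}\label{eq:EL}
\lambda\frac{B-A^i}{s}+J_B=f^{i+1},\qquad d_B^*J_B=0,\qquad E(B)\le E(A^i)+\frac{s}{2\lambda}\|f^{i+1}\|^2 .
\end{equation}
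\end{lemma}

\begin{proof}
Along a minimizing sequence $B_k$, both $\|B_k-A^i\|$ and $E(B_k)$ are bounded. By Corollary~\ref{cor:weak}(a), a weak limit point lies in $\Mc$ and is a minimizer.

For $\varphi\in\Dc^1$, the function $\varepsilon\mapsto\Phi_s(B+\varepsilon\varphi)$ is a polynomial by~\eqref{eq:expansion}. Its derivative vanishes at zero, which is the first equation.

For $\xi\in\Dc^0$, let $B_\varepsilon$ be the image of $B$ under the smooth gauge transformation $\gamma=\exp(\varepsilon\xi)$. Locally, $B_\varepsilon=\gamma^{-1}\dr\gamma+\gamma^{-1}B\gamma$. Then $B_\varepsilon\in\Mc$ and $E(B_\varepsilon)=E(B)$, and $(B_\varepsilon-B)/\varepsilon\to d_B\xi$ in $H$. Differentiating $\Phi_s(B_\varepsilon)$ at zero and using the first equation yields $(J_B,d_B\xi)=0$.

The energy bound follows from $\Phi_s(B)\le\Phi_s(A^i)=E(A^i)$ and Young's inequality.
\end{proof}

We take for $A^{i+1}$ any minimizer of $\Phi_h$ and set $u^{i+1}=(A^{i+1}-A^i)/h$. Comparing $A^{i+1}$ with $A^i$ recovers only half of the dissipation in~\eqref{eq:energyheat}. The other half is supplied by a second minimizer with a shorter step, which is a form of De~Giorgi's variational interpolation~\cite[Ch.~3]{AGS}.

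\begin{lemma}\label{lem:DG}
There are $s\in(0,h)$ and a minimizer $\tilde A^{i+1}$ of $\Phi_s$ such that, with $\tilde u^{i+1}=(\tilde A^{i+1}-A^i)/s$,
\begin{equation}\label{eq:step}
E(A^{i+1})+\frac{\lambda h}{2}\bigl(\|u^{i+1}\|^2+\|\tilde u^{i+1}\|^2\bigr)\le E(A^i)+h(f^{i+1},u^{i+1}).
\end{equation}
\end{lemma}

\begin{proof}
As a function of $1/s$, the value $m(s)$ is a finite minimum of affine functions, hence concave. Thus $m$ is locally Lipschitz on $(0,\infty)$. It is also nonincreasing and bounded above by $E(A^i)$, so that
\[
\int_0^h-m'(s)\,\dr s\le E(A^i)-m(h).
\]
Consequently, $m$ has a point of differentiability $s\in(0,h)$ with $-h\,m'(s)\le E(A^i)-m(h)$. Let $\tilde A^{i+1}$ minimize $\Phi_s$. The function $r\mapsto\Phi_r(\tilde A^{i+1})-m(r)$ is nonnegative and vanishes at $r=s$, which gives $-m'(s)=\frac\lambda2\|\tilde u^{i+1}\|^2$. Inserting this and $m(h)=\Phi_h(A^{i+1})$ proves~\eqref{eq:step}.
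\end{proof}

\section{Existence and uniqueness of solutions}\label{sec:existence}

We first show that the two weak formulations are strong enough to single out a smooth solution when one exists. This does not depend on the time-stepping scheme. The argument is the relative energy method, as used for instance in~\cite{Struwe99}.

\begin{theorem}\label{thm:unique}
Let $M$ be compact and let $B$ be a smooth solution of~\eqref{eq:heat}, or of~\eqref{eq:wave}, on $[0,T]\times M$. Then every solution $A$ of Problem~\ref{prob:heat}, or of Problem~\ref{prob:wave}, respectively, with the same initial data coincides with $B$ on $[0,T]$.
\end{theorem}

\begin{proof}
Put $a=A-B$ and $y=\|a\|^2+\|F_A-F_B\|^2$. Constants may depend on $B$. For smooth two-forms $\beta$, the definition of the curvature gives
\begin{equation}\label{eq:diffF}
(F_A-F_B,\beta)=(a,d_B^*\beta)+\tfrac12([a\wedge a],\beta).
\end{equation}
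Let $L=E(B)+(J_B,a)$, so that $L(0)=E(A^0)$. Choosing $\beta=F_B$ shows that
\begin{equation}\label{eq:rel}
E(A)-L=\tfrac12\|F_A-F_B\|^2+\tfrac12([a\wedge a],F_B)\ge\tfrac12\|F_A-F_B\|^2-C_0\|a\|^2 .
\end{equation}
Next, we have $d_AB'=d_BB'+[a\wedge B']$ and $(\partial_tJ_B,a)=(a,d_B^*d_BB')+(F_B,[a\wedge B'])$. Using~\eqref{eq:diffF} with $\beta=d_BB'$, we obtain
\begin{gather*}
(F_A,d_AB')=(J_B,B')+(\partial_tJ_B,a)+q,\\
q=\tfrac12([a\wedge a],d_BB')+(F_A-F_B,[a\wedge B']).
\end{gather*}
Hence, for almost all $t$,
\begin{equation}\label{eq:Lprime}
L'=(F_A,d_AB')+(J_B,a')-q,\qquad|q|\le Cy .
\end{equation}

For the heat flow, $(F_A,d_AB')=-(A',B')$ and $J_B=-B'$. Combining~\eqref{eq:Lprime} with~\eqref{eq:energyheat} gives
\begin{equation}\label{eq:relheat}
E(A(t))-L(t)+\int_0^t\|a'\|^2\,\dr s\le\int_0^tq\,\dr s .
\end{equation}
For the hyperbolic problem, \eqref{eq:weakwave} and $B''=-J_B$ imply
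\[
\frac{\dr}{\dr t}\Bigl((V,B')-\tfrac12\|B'\|^2\Bigr)=-(F_A,d_AB')-(J_B,a')=-L'-q ,
\]
and together with~\eqref{eq:energywave} this gives
\begin{equation}\label{eq:relwave}
E(A(t))-L(t)+\tfrac12\|a'(t)\|^2\le\int_0^tq\,\dr s .
\end{equation}
In both cases $a(0)=0$, and therefore
\[
(C_0+1)\|a(t)\|^2\le\int_0^t\|a'\|^2+(C_0+1)^2\|a\|^2\,\dr s .
\]
We add this inequality to~\eqref{eq:relheat} or~\eqref{eq:relwave} and use~\eqref{eq:rel}. This yields $z(t)\le C\int_0^tz\,\dr s$, where $z=y$ in the first case and $z=y+\|a'\|^2$ in the second. Since $z$ is bounded, Gronwall's lemma shows that $z=0$.
\end{proof}

We now turn to existence. For $t\in(t_i,t_{i+1}]$, let $A_h(t)$, $\tilde A_h(t)$, $u_h(t)$, $\tilde u_h(t)$ and $f_h(t)$ be the corresponding quantities of section~\ref{sec:discretization} with index $i+1$.

\begin{theorem}\label{thm:forced}
Let $\lambda,T>0$, $f\in L_2(0,T;H)$ and $A^0\in\Ac$. There is a curve $A\colon[0,T]\to\Mc$ with $A(0)=A^0$ and $A-A^0\in H^1(0,T;H)$ that has the following properties.
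\begin{itemize}
\item[\upshape(a)] Along a subsequence of step sizes, $A_h(t)-A(t)\wto0$ and $\tilde A_h(t)-A(t)\wto0$ in $H$ for every $t\in(0,T]$.
\item[\upshape(b)] For almost all $t$, the connection $A(t)$ has a current, with $\lambda A'+J_A=f$ and $d_A^*J_A=0$.
\item[\upshape(c)] For all $t\in[0,T]$,
\begin{equation}\label{eq:energyforced}
E(A(t))+\lambda\int_0^t\|A'\|^2\,\dr s\le E(A^0)+\int_0^t(f,A')\,\dr s .
\end{equation}
\end{itemize}
\end{theorem}

The proof occupies sections~\ref{sec:estimates} and~\ref{sec:limit}. Our two main results are derived from it.

\begin{theorem}\label{thm:heat}
Problem~\ref{prob:heat} has a solution for every $A^0\in\Ac$.
\end{theorem}

\begin{proof}
Apply Theorem~\ref{thm:forced} with $\lambda=1$ and $f=0$ successively on the intervals $[j,j+1]$, starting each time from $A(j)\in\Ac$. The inequalities~\eqref{eq:energyforced} add up to~\eqref{eq:energyheat}.
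\end{proof}

\begin{theorem}\label{thm:wave}
Problem~\ref{prob:wave} has a solution for all $A^0\in\Ac$ and $V^0\in H$ with $d_{A^0}^*V^0=0$.
\end{theorem}

This is proved in section~\ref{sec:hyperbolic}. Negative times are covered by replacing $V^0$ with $-V^0$. By Theorem~\ref{thm:unique}, on a closed manifold every smooth solution that becomes singular in finite time is thereby continued to a global weak solution.

\subsection{Discrete energy estimates}\label{sec:estimates}

Summation of~\eqref{eq:step} gives, for $t\in(t_i,t_{i+1}]$,
\begin{equation}\label{eq:sum}
E(A_h(t))+\frac\lambda2\int_0^{t_{i+1}}\|u_h\|^2+\|\tilde u_h\|^2\,\dr s\le E(A^0)+\int_0^{t_{i+1}}(f_h,u_h)\,\dr s .
\end{equation}
The step functions $f_h$ converge to $f$ strongly in $L_2(0,T;H)$, and their norms do not exceed that of $f$. We apply Young's inequality to the last term in~\eqref{eq:sum}, and then the energy bound in~\eqref{eq:EL} to $\tilde A_h$. This gives
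\begin{equation}\label{eq:bounds}
\sup_t\bigl(E(A_h(t))+E(\tilde A_h(t))\bigr)+\int_0^T\|u_h\|^2+\|\tilde u_h\|^2\,\dr t\le C
\end{equation}
with $C$ independent of $h$. In particular,
\begin{equation}\label{eq:close}
\|A_h(t)-\tilde A_h(t)\|\le h\bigl(\|u_h(t)\|+\|\tilde u_h(t)\|\bigr)\le C\sqrt h .
\end{equation}

\subsection{Proof of Theorem~\ref{thm:forced}}\label{sec:limit}

By~\eqref{eq:bounds} we can choose a subsequence with $u_h\wto u$ and $\tilde u_h\wto\tilde u$ in $L_2(0,T;H)$. Define $A(t)=A^0+\int_0^tu\,\dr s$. Since $A_h(t)=A^0+\int_0^{t_{i+1}}u_h\,\dr s$ for $t\in(t_i,t_{i+1}]$, statement~(a) follows with the help of~\eqref{eq:close}. By Corollary~\ref{cor:weak}(a), we have $A(t)\in\Mc$ for all $t$, with bounded energy.

To prove (b), let $(B_h,w_h,w)$ stand for either $(A_h,u_h,u)$ or $(\tilde A_h,\tilde u_h,\tilde u)$. By~\eqref{eq:EL}, the currents $J_{B_h}=f_h-\lambda w_h$ converge weakly to $f-\lambda w$ in $L_2(0,T;H)$. Fix $\varphi\in\Dc^1$ and consider
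\[
\varepsilon_h(t)=(F_{B_h(t)},d_{B_h(t)}\varphi)-(F_{A(t)},d_{A(t)}\varphi).
\]
These functions are measurable by Remark~\ref{rem:cont} and uniformly bounded by~\eqref{eq:bounds}. For $\Lambda>0$, let $S_h$ be the set of times at which $\|J_{B_h(t)}\|\le\Lambda$. Its complement has measure at most $C\Lambda^{-2}$. If a time $t$ belongs to $S_h$ for infinitely many $h$, then $\varepsilon_h(t)\to0$ along these $h$, by~(a) and Corollary~\ref{cor:weak}(b). Thus $1_{S_h}\varepsilon_h\to0$ pointwise, and dominated convergence gives
\[
\limsup_{h\to0}\int_0^T|\varepsilon_h|\,\dr t\le C\Lambda^{-2}.
\]
As $\Lambda$ is arbitrary, $\varepsilon_h\to0$ in $L_1(0,T)$. It follows that
\[
(F_{A(t)},d_{A(t)}\varphi)=(f(t)-\lambda w(t),\varphi)\quad\text{for almost all }t .
\]
Using a countable family of test forms that is dense in the $C^1$ sense with controlled supports, the exceptional set can be chosen independently of $\varphi$. Hence $J_A=f-\lambda w$ almost everywhere. This holds for both choices of $w$, so we obtain the first equation in~(b) and also
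\begin{equation}\label{eq:same}
\tilde u=u=A'.
\end{equation}

By Fatou's lemma, for almost every $t$ there is a further subsequence, depending on $t$, along which $J_{A_h(t)}$ is bounded in $H$. It converges weakly to $J_{A(t)}$ by Corollary~\ref{cor:weak}(b). Corollary~\ref{cor:weak}(c) then carries the second equation in~\eqref{eq:EL} over to the limit, which completes the proof of~(b).

For (c) we pass to the limit in~\eqref{eq:sum}. The right side converges to that of~\eqref{eq:energyforced}, because $f_h$ converges strongly. On the left we use Corollary~\ref{cor:weak}(a), the weak lower semicontinuity of norms, and~\eqref{eq:same}.\hfill\qedsymbol

\section{The hyperbolic equations}\label{sec:hyperbolic}

In this section we prove Theorem~\ref{thm:wave}. As in~\cite{BKS}, the acceleration is replaced by a difference quotient of the velocity with a delay $\theta\in(0,1]$, which turns the equation into a succession of forced flows. We then have to recover the Gauss law, and to pass to the limit although the currents are not bounded in $L_2$. Let $\Ec=E(A^0)+\frac12\|V^0\|^2$.

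\subsection{The delayed problem}

Set $A_\theta(t)=A^0+tV^0$ for $t\in[-\theta,0]$. For negative times no bound on the curvature is needed. Writing $V_\theta=A_\theta'$, we extend $A_\theta$ successively to the intervals $[j\theta,(j+1)\theta]$, $j\ge0$, by Theorem~\ref{thm:forced} with $\lambda=1/\theta$ and $f=V_\theta(\cdot-\theta)/\theta$. For $t\ge0$ we introduce the averages
\[
\bar A_\theta(t)=\frac1\theta\int_{t-\theta}^tA_\theta\,\dr s,\qquad W_\theta(t)=\bar A_\theta'(t)=\frac1\theta\int_{t-\theta}^tV_\theta\,\dr s .
\]
Then $W_\theta'=(V_\theta-V_\theta(\cdot-\theta))/\theta$, and Theorem~\ref{thm:forced}(b) states that almost everywhere
\begin{equation}\label{eq:delay}
W_\theta'+J_{A_\theta}=0,\qquad d_{A_\theta}^*W_\theta'=0,\qquad\text{with }W_\theta(0)=V^0 .
\end{equation}
We add the inequalities~\eqref{eq:energyforced} and use the identity $2(v-w,v)=\|v\|^2-\|w\|^2+\|v-w\|^2$ with $v=V_\theta(s)$ and $w=V_\theta(s-\theta)$. For all $t\ge0$, this gives
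\begin{equation}\label{eq:delayenergy}
E(A_\theta(t))+\frac1{2\theta}\int_{t-\theta}^t\|V_\theta\|^2\,\dr s+\frac\theta2\int_0^t\|W_\theta'\|^2\,\dr s\le\Ec .
\end{equation}
By the Cauchy--Schwarz inequality, and by covering $(0,T)$ with intervals of length $\theta$, we deduce
\begin{gather}
E(A_\theta(t))+\tfrac12\|W_\theta(t)\|^2\le\Ec,\label{eq:d1}\\
\|A_\theta(t)-\bar A_\theta(t)\|\le\theta\sqrt{2\Ec},\qquad\int_0^T\|V_\theta\|^2\,\dr t\le2\Ec(T+1).\label{eq:d2}
\end{gather}

\subsection{An approximate Gauss law}

Fix $\xi\in\Dc^0$. By invariance of the inner product on $\fg$, we have $(W,[W,\xi])=0$ for every $W\in H$. Since $\bar A_\theta'=W_\theta$, it follows from~\eqref{eq:delay} that
\[
\frac{\dr}{\dr t}(W_\theta,d_{\bar A_\theta}\xi)=(W_\theta',d_{\bar A_\theta}\xi)=(W_\theta',[\bar A_\theta-A_\theta,\xi]).
\]
At $t=0$ we have $\bar A_\theta=A^0-\frac\theta2V^0$, so that $(W_\theta,d_{\bar A_\theta}\xi)=(V^0,d_{A^0}\xi)=0$. Therefore
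\[
(W_\theta(t),d_{A_\theta(t)}\xi)=(W_\theta(t),[A_\theta(t)-\bar A_\theta(t),\xi])-\int_0^t(W_\theta',[A_\theta-\bar A_\theta,\xi])\,\dr s .
\]
The right side contains no derivative of $\xi$. Estimating it by~\eqref{eq:delayenergy}--\eqref{eq:d2}, we arrive at
\begin{equation}\label{eq:approxgauss}
(W_\theta(t),d_{A_\theta(t)}\xi)=\int_M\langle r_\theta(t),\xi\rangle,\qquad\|r_\theta(t)\|_{L_1(M)}\le C\Ec\bigl(\theta+\sqrt{\theta t}\bigr),
\end{equation}
where $r_\theta(t)$ does not depend on $\xi$.

\subsection{Proof of Theorem~\ref{thm:wave}}

For $\varphi\in\Dc^1$, the derivative of $(W_\theta,\varphi)$ equals $-(F_{A_\theta},d_{A_\theta}\varphi)$. By~\eqref{eq:d1} and~\eqref{eq:d2}, it is bounded on bounded time intervals, uniformly in $\theta$. The Arzel\`a--Ascoli theorem and a diagonal argument thus provide a sequence $\theta\to0$ such that
\[
W_\theta(t)\wto V(t)\quad\text{in $H$ for all }t\ge0,
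\]
where $V$ is weakly continuous and $V(0)=V^0$. Let $A(t)=A^0+\int_0^tV\,\dr s$. From $\bar A_\theta'=W_\theta$ and~\eqref{eq:d2} we obtain $A_\theta(t)-A(t)\wto0$ for all $t$.

By Corollary~\ref{cor:weak}(a), we have $A(t)\in\Ac$, and~\eqref{eq:d1} implies the energy inequality~\eqref{eq:energywave}. Corollary~\ref{cor:weak}(c) and~\eqref{eq:approxgauss} give the Gauss law~\eqref{eq:gauss} for every $t$.

It remains to verify~\eqref{eq:weakwave}. For this we apply Proposition~\ref{prop:weak} in space-time. Let $U=(0,T)\times U'$, where $U'$ is relatively compact in a chart over which $P$ is trivialized. We regard $A_\theta$ as a connection on $U$ with vanishing time component. These connections converge weakly to $A$ in $L_2(U)$. Their curvatures consist of the components of $F_{A_\theta(t)}$ and of $V_\theta$, and are therefore bounded in $L_2(U)$ by~\eqref{eq:d1} and~\eqref{eq:d2}. By~\eqref{eq:chart} and~\eqref{eq:delay}, for each spatial index $\nu$ and all $\psi\in C_c^\infty(U;\fg)$,
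\[
\int_U-\langle\varrho W_\theta^\nu,\partial_t\psi\rangle+\sum_{\mu=1}^n\langle\varrho F_{A_\theta}^{\mu\nu},D_\mu^{A_\theta}\psi\rangle\,\dr x\,\dr t=0 .
\]
This is an equation of the form~\eqref{eq:div} with $N=n+1$ and zero right side. The fields $W_\theta$ and $F_{A_\theta}$ converge weakly in $L_2(U)$ to $V$ and $F_A$. By Proposition~\ref{prop:weak}(b), the same equation holds for $V$ and $A$.

A partition of unity now shows that, for every $\varphi\in\Dc^1$, the function $(V,\varphi)$ has the distributional derivative $-(F_A,d_A\varphi)$ on $(0,\infty)$. Both functions are continuous on $[0,\infty)$, by Remark~\ref{rem:cont}, and~\eqref{eq:weakwave} follows.\hfill\qedsymbol

\section{Outlook}\label{sec:outlook}

The solutions of Chen and Struwe~\cite{CS} are smooth outside a closed set of parabolic codimension two. It is natural to ask whether Problem~\ref{prob:heat} has solutions that are smooth, modulo gauge, outside a set of codimension four. A proof along the usual lines would require a localized energy inequality and a monotonicity formula, which we have not derived for our scheme. For the hyperbolic problem, a localized energy inequality would also give a finite speed of propagation. Uniqueness after the first singular time is not addressed by our arguments, since the minimizers in~\eqref{eq:min} need not be unique. Finally, the proof of Proposition~\ref{prop:weak}(b) uses little more than the fact that $G$ acts by isometries. We therefore expect the method to extend to the Yang--Mills--Higgs equations.

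\appendix

\section{The splitting of square integrable connections}\label{app}

Here we prove Lemma~\ref{lem:split}, using an axial gauge whose base point is chosen by averaging. Axial gauges for flat $L_2$ connections appear in the work of Auckly and Kapitanski~\cite{AK}, and averaging over base points of gauges is used in~\cite{TT}. The point of the argument below is that mollification approximates the curvature in $L_1$, and that this suffices to obtain the estimate in $L_2$.

\subsection{Smooth connections}

Write $Q=I_1\times\dots\times I_N$. For $y\in Q$ and a nonnegative function $\phi$ on $Q$, define
\[
T_y\phi(x)=\sum_{k=1}^N\int_{I_k}\phi(x_1,\dots,x_{k-1},s,y_{k+1},\dots,y_N)\,\dr s .
\]
Applying H\"older's inequality and Fubini's theorem to each term gives
\begin{equation}\label{eq:T}
\Bigl(\frac1{|Q|}\int_Q\|T_y\phi\|_{L_p(Q)}^p\,\dr y\Bigr)^{1/p}\le N\delta\,\|\phi\|_{L_p(Q)},\qquad p=1,2 .
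\end{equation}

Let $A$ be smooth on $\overline Q$, and let $\Pi_k=\{x\in Q\colon x_l=y_l\text{ for all }l>k\}$, so that $\Pi_0=\{y\}$ and $\Pi_N=Q$. Set $g(y)=I$. For $k=1,\dots,N$, extend $g$ from $\Pi_{k-1}$ to $\Pi_k$ by solving the ordinary differential equation $\partial_kg=-A_kg$. This defines a smooth map $g\colon Q\to G$. The connection
\[
B=g^{-1}\dr g+g^{-1}Ag
\]
satisfies $F_B=g^{-1}F_Ag$, and $B_k=0$ on $\Pi_k$. For $j<k$, the direction $x_j$ is tangential to $\Pi_k$, and hence $\partial_kB_j=(F_B)_{kj}$ on $\Pi_k$. Starting from $B_j=0$ on $\Pi_j$ and integrating successively in the directions $k=j+1,\dots,N$, we find
\[
B_j(x)=\sum_{k>j}\int_{y_k}^{x_k}(F_B)_{kj}(x_1,\dots,x_{k-1},s,y_{k+1},\dots,y_N)\,\dr s .
\]
Since $|F_B|=|F_A|$, this shows that, with $C$ depending only on $N$,
\begin{equation}\label{eq:axial}
|B|\le C\,T_y|F_A|\quad\text{on }Q .
\end{equation}

\subsection{Proof of Lemma~\ref{lem:split}}

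Let $A^{(l)}$ be mollifications of $A$ that converge to $A$ in $L_2(Q)$. The distributions $\partial_\mu A_\nu-\partial_\nu A_\mu=(F_A)_{\mu\nu}-[A_\mu,A_\nu]$ are integrable on $U$, so their mollifications converge in $L_1(Q)$. The commutators of the $A^{(l)}$ converge in $L_1(Q)$ as well. Thus $\phi_l=|F_{A^{(l)}}-F_A|\to0$ in $L_1(Q)$, and after passing to a subsequence we may assume $\sum_l\|\phi_l\|_{L_1(Q)}<\infty$.

By~\eqref{eq:T} with $p=1$, we have $T_y\phi_l\to0$ in $L_1(Q)$ for almost every $y$. By~\eqref{eq:T} with $p=2$, we can fix such a $y$ for which in addition
\begin{equation}\label{eq:goody}
\bigl\|T_y|F_A|\bigr\|_{L_2(Q)}\le N\delta\,\|F_A\|_{L_2(Q)} .
\end{equation}
Let $g^{(l)}$ and $B^{(l)}$ be constructed from $A^{(l)}$ with this base point. By~\eqref{eq:axial},
\[
|B^{(l)}|\le C\,T_y|F_A|+C\,T_y\phi_l,\qquad\dr g^{(l)}=g^{(l)}B^{(l)}-A^{(l)}g^{(l)} .
\]
Hence the $B^{(l)}$ are uniformly integrable, and the $g^{(l)}$ are bounded in $W^1_1(Q)$. Along a subsequence, $B^{(l)}\wto B$ in $L_1(Q;\fg^N)$ by the Dunford--Pettis theorem, and $g^{(l)}\to g$ in $L_1(Q)$ and almost everywhere by Rellich's theorem. The limit $g$ takes values in $G$.

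Weak lower semicontinuity of the $L_1$-norm on each measurable subset of $Q$ gives $|B|\le C\,T_y|F_A|$ almost everywhere. By Egorov's theorem, $g^{(l)}B^{(l)}\wto gB$ in $L_1(Q)$, and therefore $\dr g=gB-Ag$. The right side is square integrable, so $g\in H^1(Q;G)$. With $b=gBg^{-1}$ we obtain $A=\omega(g)+b$, and the asserted bound on $b$ follows from~\eqref{eq:goody}.\hfill\qedsymbol

\begin{thebibliography}{99}

\bibitem{AGS} L.~Ambrosio, N.~Gigli, and G.~Savar\'e. \emph{Gradient flows in metric spaces and in the space of probability measures}. Birkh\"auser, Basel, second edition, 2008.

\bibitem{AK} D.~Auckly and L.~Kapitanski. Holonomy and Skyrme's model. \emph{Comm. Math. Phys.}, 240:97--122, 2003.

\bibitem{BEKU} M.~Bachmayr, H.~Eisenmann, E.~Kieri, and A.~Uschmajew. Existence of dynamical low-rank approximations to parabolic problems. \emph{Math. Comp.}, 90:1799--1830, 2021.

\bibitem{BKS} B.~Bene\v{s}ov\'a, M.~Kampschulte, and S.~Schwarzacher. A variational approach to hyperbolic evolutions and fluid-structure interactions. arXiv:2008.04796, 2020.

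\bibitem{CST} T.~Cazenave, J.~Shatah, and A.~S. Tahvildar-Zadeh. Harmonic maps of the hyperbolic space and development of singularities in wave maps and Yang--Mills fields. \emph{Ann. Inst. H. Poincar\'e Phys. Th\'eor.}, 68:315--349, 1998.

\bibitem{CG} G.-Q.~G. Chen and T.~P. Giron. Weak continuity of curvature for connections in $L^p$. arXiv preprint, 2021.

\bibitem{CS} Y.~Chen and M.~Struwe. Existence and partial regularity results for the heat flow for harmonic maps. \emph{Math. Z.}, 201:83--103, 1989.

\bibitem{Donaldson} S.~K. Donaldson. Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles. \emph{Proc. London Math. Soc.}, 50:1--26, 1985.

\bibitem{EM} D.~M. Eardley and V.~Moncrief. The global existence of Yang--Mills--Higgs fields in 4-dimensional Minkowski space. I, II. \emph{Comm. Math. Phys.}, 83:171--212, 1982.

\bibitem{Gastel} A.~Gastel. Singularities of first kind in the harmonic map and Yang--Mills heat flows. \emph{Math. Z.}, 242:47--62, 2002.

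\bibitem{HT} M.-C. Hong and G.~Tian. Asymptotical behaviour of the Yang--Mills flow and singular Yang--Mills connections. \emph{Math. Ann.}, 330:441--472, 2004.

\bibitem{KS} C.~Kelleher and J.~Streets. Singularity formation of the Yang--Mills flow. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 35:1655--1686, 2018.

\bibitem{KM} S.~Klainerman and M.~Machedon. Finite energy solutions of the Yang--Mills equations in $\R^{3+1}$. \emph{Ann. of Math.}, 142:39--119, 1995.

\bibitem{KST} J.~Krieger, W.~Schlag, and D.~Tataru. Renormalization and blow up for the critical Yang--Mills problem. \emph{Adv. Math.}, 221:1445--1521, 2009.

\bibitem{Naito} H.~Naito. Finite time blowing-up for the Yang--Mills gradient flow in higher dimensions. \emph{Hokkaido Math. J.}, 23:451--464, 1994.

\bibitem{OT} S.-J. Oh and D.~Tataru. The threshold conjecture for the energy critical hyperbolic Yang--Mills equation. \emph{Ann. of Math.}, 194:393--473, 2021.

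\bibitem{PR} M.~Petrache and T.~Rivi\`ere. The resolution of the Yang--Mills Plateau problem in super-critical dimensions. \emph{Adv. Math.}, 316:469--540, 2017.

\bibitem{Rade} J.~R\aa de. On the Yang--Mills heat equation in two and three dimensions. \emph{J. Reine Angew. Math.}, 431:123--163, 1992.

\bibitem{RS} R.~Rossi and G.~Savar\'e. Gradient flows of non convex functionals in Hilbert spaces and applications. \emph{ESAIM Control Optim. Calc. Var.}, 12:564--614, 2006.

\bibitem{Schlatter} A.~Schlatter. Global existence of the Yang--Mills flow in four dimensions. \emph{J. Reine Angew. Math.}, 479:133--148, 1996.

\bibitem{Shatah} J.~Shatah. Weak solutions and development of singularities of the $SU(2)$ $\sigma$-model. \emph{Comm. Pure Appl. Math.}, 41:459--469, 1988.

\bibitem{Struwe94} M.~Struwe. The Yang--Mills flow in four dimensions. \emph{Calc. Var. Partial Differential Equations}, 2:123--150, 1994.

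\bibitem{Struwe99} M.~Struwe. Uniqueness for critical nonlinear wave equations and wave maps via the energy inequality. \emph{Comm. Pure Appl. Math.}, 52:1179--1188, 1999.

\bibitem{TT} T.~Tao and G.~Tian. A singularity removal theorem for Yang--Mills fields in higher dimensions. \emph{J. Amer. Math. Soc.}, 17:557--593, 2004.

\bibitem{Uhlenbeck} K.~K. Uhlenbeck. Connections with $L^p$ bounds on curvature. \emph{Comm. Math. Phys.}, 83:31--42, 1982.

\bibitem{Waldron} A.~Waldron. Long-time existence for Yang--Mills flow. \emph{Invent. Math.}, 217:1069--1147, 2019.

\end{thebibliography}

\end{document}
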